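\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bu}{\mathbf{u}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\title{A counterexample to the Lech--Hironaka conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(R,\m)\to(S,\n)$ be a flat local extension with $\dim R=\dim S$. Lech asked in 1964 whether some iterated sum of the Hilbert function of $R$ is bounded above by that of $S$, and Hironaka asked in 1970 whether $l(R/\m^j)\leq l(S/\n^j)$ for all $j$. We answer both questions in the negative over every field of positive characteristic. The examples are finite free extensions of Artinian local rings, and Hironaka's inequality fails in a fixed degree by an arbitrarily large factor.
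\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a Noetherian local ring $(R,\m)$, let $H_R(t)=\sum_j l(\m^j/\m^{j+1})t^j$ be its Hilbert series and let $H^{(i)}_R=(1-t)^{-i}H_R$ be the $i$-th sum transform. We compare such series coefficient by coefficient. The following two statements originate in questions of Lech \cite{Lec64} and Hironaka \cite{Hir70}.

\begin{conjecture}[Lech--Hironaka]\label{conj}
Let $(R,\m)\to(S,\n)$ be a flat local extension with $\dim R=\dim S$. Then:
\begin{enumerate}
\item $H_R^{(i)}\leq H_S^{(i)}$ for some $i\geq0$;
\item $H_R^{(1)}\leq H_S^{(1)}$, that is, $l(R/\m^j)\leq l(S/\n^j)$ for every $j$.
\end{enumerate}
\end{conjecture}

Either statement implies the inequality $e(R)\leq e(S)$ of multiplicities conjectured in \cite{Lec60}. Ma proved that inequality in dimension three in equal characteristic \cite{Ma17} and for standard graded base rings \cite{Ma23}, and a proof in general has recently been given in \cite{OAI26}. Conjecture \ref{conj} predicts that the comparison already holds on each infinitesimal neighborhood of the closed point. It is also tied, through \cite{LL81}, to the problem of extending Bennett's localization inequality \cite{Ben70} to arbitrary Noetherian local rings. The evidence for it includes the following:
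\begin{enumerate}
\item the embedding dimension cannot drop, and the conjecture holds when $S/\m S$ is a complete intersection \cite{Lec64};
\item it holds under various hypotheses on the deformations of $S/\m S$, for instance when they are all tangentially flat \cite{Her90}, \cite{Her94};
\item part (1) holds for residually rational maps of algebras over a field when the tangent cone of $S/\m S$ is defined by quadratic monomials \cite{Ric02}.
\end{enumerate}

Our main theorem shows that even the weaker part of the conjecture is false.

\begin{theorem}\label{main}
Let $K$ be a field of characteristic $p>0$. In every dimension, there is a finite free extension $R\to S$ of complete Cohen--Macaulay local $K$-algebras with residue field $K$ such that $H_R^{(i)}\leq H_S^{(i)}$ fails for every $i\geq 0$.
\end{theorem}

This is a consequence of a quantitative statement, which also rules out repairing the conjecture by a constant factor.

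\begin{theorem}\label{technical}
Let $K$ be a field of characteristic $p>0$. There is an integer $k$, depending only on $p$, with the following property. For every $\varepsilon>0$ there is a finite free extension $(R,\m)\to(S,\n)$ of Artinian local $K$-algebras with residue field $K$ such that
$$l(S/\n^{k+1})<\varepsilon\cdot l(\m^k/\m^{k+1}),$$
and such that $H_S(t)<\varepsilon\cdot H_R(t)$ for some real number $0<t<1$.
\end{theorem}

The construction depends on a large integer $n$. The ring $R$ is graded of top degree $k$, and $R_k$ is larger than $R_{k-j}$ by a factor of order at least $n^{20j-2}$. The algebra $S$ has only $O(n^{15})$ generators over $R$, and yet $R_k\subseteq\n^{k+1}$. So $\gr_\n S$ loses nearly all of $R$, and the new generators are too few to compensate. The proof is self-contained. It uses the characteristic essentially, and we do not settle the conjecture for rings containing $\mathbb{Q}$.

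Section 2 contains a numerical criterion and a recipe for base rings. In Section 3 we prove an identity for differential operators in characteristic $p$. In Section 4 we use it to build $R$, together with free $R$-modules on which every element of $R_k$ is a polynomial of high order in $n$ commuting operators. In Section 5 we assemble these modules into a cyclic one, which is the ring $S$.

\section{Preliminaries on Hilbert series and multilinear maps}

Throughout, $K$ is a field of characteristic $p>0$. Unadorned tensor products, and from now on dimensions, are taken over $K$.

\subsection{A numerical criterion}

\begin{lemma}\label{criterion}
Let $R=R_0\oplus\dots\oplus R_k$ be a standard graded $K$-algebra with $R_k\neq0$. Let $(S,\n)$ be an Artinian local $R$-algebra generated by $c\geq2$ elements of $\n$, and suppose $R_kS\subseteq\n^{k+1}$. Put $\varepsilon_0=\sum_{j=1}^kc^j\dim R_{k-j}/\dim R_k$. Then
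$$l(S/\n^{k+1})\leq4\varepsilon_0\dim R_k\quad\text{and}\quad H_S(1/c)\leq4\varepsilon_0H_R(1/c).$$
\end{lemma}
\begin{proof}
The ring $\gr_\n S$ is a graded quotient of a polynomial ring in $c$ variables over $R/R_k$. Since $(1-1/c)^{-c}\leq4$, we get $H_S(1/c)\leq4\varepsilon_0c^{-k}\dim R_k$. Now use $c^{-k}l(S/\n^{k+1})\leq H_S(1/c)$ and $c^{-k}\dim R_k\leq H_R(1/c)$.
\end{proof}

\subsection{Parameters} Fix a power $q\geq10^6p$ of $p$, and set
$$L=400,\qquad r=\lfloor q/403\rfloor,\qquad h=q-1-rL,\qquad k=r+h+2.$$
Then $r\geq2000p$ and $3r-1\leq h\leq4r$, so that
\begin{equation}\label{numerics}
\begin{gathered}
h\geq3L,\qquad p<k\leq q/20,\qquad (k-1)L\geq2q,\\
80(r+h)\leq2q-1,\qquad 20(3r+2h+k)\leq q-h.
\end{gathered}
\end{equation}
Let $n$ be a sufficiently large multiple of $p$. Constants implied by $O(\cdot)$ depend only on $q$. Put
$$\Gamma=n^{20},\qquad w=n^{q-1}\Gamma,\qquad P=K[x_1,\dots,x_n],\qquad T=K[z_1,\dots,z_n].$$
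The top degree piece of $R$ will be $\Sigma=P_{2q-1}\otimes K^w$. We fix a basis $s_1,\dots,s_N$ of $\Sigma$, and note that $\Gamma^k\leq N\leq n^{4q}$ and $wn^{2q-1}=O(N)$.

\subsection{The ring of a family of multilinear maps}\label{rings}
Let $\mu\colon\bigotimes_{\lambda\in\mathcal L}V_\lambda\to\Sigma$ be a linear map, where $\mathcal L$ is a set of $k$ \emph{labels} and the $V_\lambda$ are finite dimensional. For $U\subseteq\mathcal L$ put
$$V_U=\bigotimes_{\lambda\in U}V_\lambda,\qquad \overline V_U=V_U/\{v\mid \mu(v\otimes V_{\mathcal L\setminus U})=0\}.$$
To a finite family $(\mu^\gamma)$ of such maps we attach the commutative graded ring
$$R=K\oplus\Big(\bigoplus_\gamma\ \bigoplus_{\emptyset\neq U\subsetneq\mathcal L^\gamma}\overline V{}^\gamma_U\Big)\oplus\Sigma,$$
where $\overline V{}^\gamma_U$ has degree $|U|$ and $\Sigma$ has degree $k$. The product of $\overline V{}^\gamma_U$ and $\overline V{}^{\gamma'}_{U'}$ is zero unless $\gamma=\gamma'$ and $U\cap U'=\emptyset$. In that case it is induced by the tensor product, followed by $\mu^\gamma$ if $U\cup U'=\mathcal L^\gamma$. If some $\mu^\gamma$ is surjective, then $R$ is standard graded.

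We call the images in $R_1$ of elements of the $V^\gamma_\lambda$ the \emph{variables} of $\mu^\gamma$. Thus a product of variables vanishes if it involves two members of the family or repeats a label.

We say that $\mu$ is \emph{thin} if $\dim\overline V_U=O(N/\Gamma^{k-|U|})$ for all $U$. For example, take spaces $X_1,\dots,X_{k-1}$ of dimension $\Gamma$ and $X_k$ of dimension $\lceil N/\Gamma^{k-1}\rceil$. Any surjection $X_1\otimes\dots\otimes X_k\to\Sigma$ is thin. We fix one and call it the \emph{chain map}.

\subsection{Traceless endomorphisms}

\begin{lemma}\label{traceless}
In a vector space $C$ of dimension $d$ there are $O(1+\log d)$ subspaces $C'$ such that the spaces $\Hom(C/C',C')$ span the traceless endomorphisms of $C$.
\end{lemma}
\begin{proof}
Fix a basis $c_1,\dots,c_d$. Take the spans of those $c_i$ for which a given binary digit of $i$ has a given value. These yield all off-diagonal matrix units. Take also the span of the $c_i+c_{i+1}$ with $i$ odd, and the one with $i$ even. These yield the maps $(c_i+c_{i+1})\otimes(c_i^*-c_{i+1}^*)$, whose diagonals span the traceless diagonal matrices.
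\end{proof}

\section{An identity for differential operators in characteristic $p>0$}

For $f\in P_{2q-1}$, write $f(x+z)=\sum_if_i(x;z)$ with $f_i\in P_{2q-1-i}\otimes T_i$.

\begin{lemma}\label{taylor}
We have $f_q(x;z+tx)=f_q(x;z)+t^qf(x)$.
\end{lemma}
\begin{proof}
Compare the coefficients of $\lambda^q$ in
$$f(x+\lambda(z+tx))=\sum_i(1+\lambda t)^{2q-1-i}\lambda^if_i(x;z).$$
This gives $f_q(x;z+tx)=\sum_{b=0}^q\binom{q-1+b}{b}t^bf_{q-b}(x;z)$. By Lucas's theorem the binomial coefficient is $1$ in $K$ for $b=0,q$, and is $0$ otherwise.
\end{proof}

Let $W=T/(z_1^q,\dots,z_n^q)$. The formula $\phi(z+tx)=\sum_it^iD_i\phi$ defines $P$-linear operators $D_i$ on $P\otimes T$, with $D_i=0$ for $i<0$. For $i<q$ they descend to $P\otimes W$, and they satisfy $[D_i,z_\nu]=x_\nu D_{i-1}$. Put $D=D_{rL}$.

We cut $W$ into \emph{bands}: $W_i$ is the span of the monomials whose degree lies in $((i-1)L,iL]$. Thus $W_0=K$, and $W_i=0$ unless $0\leq i\leq nq$. Write multiplication by $z_\nu$ as $z_\nu'+z_\nu''$, where $z'_\nu W_i\subseteq W_i$ and $z''_\nu W_i\subseteq W_{i+1}$. The operators $z'_\nu$ make $W_i$ a $T$-module killed by $(z)^L$. The operator $D$ maps $W_i$ to $P_{rL}\otimes W_{i-r}$. On a tensor product of $T$-modules, $z_\nu$ always acts by $z_\nu\otimes1+1\otimes z_\nu$.

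Consider the grid $\mathcal G=\{0,\dots,r\}\times\{0,\dots,h+1\}$, with corners $o=(0,0)$ and $\omega=(r,h+1)$. The horizontal edge $(a-1,b)\to(a,b)$ has label $\rho_a$, and the vertical edge $(a,b-1)\to(a,b)$ has label $\sigma_b$. Choose $b_0\in\{1,h+1\}$. We call $\sigma_{b_0}$ the \emph{special} label and denote it by $*$. The other $r+h$ labels are \emph{ordinary}. Set
$$\delta(a,b)=a\ \text{ if } b<b_0,\qquad \delta(a,b)=a-r\ \text{ if } b\geq b_0.$$
In particular $\delta(o)=\delta(\omega)=0$.

Let $i$ be an integer and let $E$ be a $T$-module killed by $(z)^{2L}$. We define $P$-linear operators $Z_1,\dots,Z_n$ on
$$\bigoplus_{\bv\in\mathcal G}P\otimes W_{i+\delta(\bv)}\otimes E.$$
The diagonal blocks of $Z_\nu$ are given by the $T$-module structure of $W_{i+\delta(\bv)}\otimes E$. The other nonzero blocks lie along the edges. They are $z''_\nu$ on horizontal edges, $x_\nu$ on ordinary vertical edges, and $x_\nu D$ on special edges.

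\begin{lemma}\label{identity}
The $Z_\nu$ commute. For $f\in P_{2q-1}$, the block of $f_q(x;Z)$ from $o$ to $\omega$ is multiplication by $f$, and all other blocks vanish.
\end{lemma}
\begin{proof}
We first work on a direct sum of copies of $P\otimes W\otimes E$ indexed by $b=0,\dots,h+1$. Let $\Psi$ map the copy $b-1$ to the copy $b$, by $D$ if $b=b_0$ and by the identity otherwise. Put $\widetilde Z_\nu=z_\nu+x_\nu\Psi$.

Invert $x_1$ and let $t=z_1/x_1$. Then $t^q=0$ and $[D_j,t]=D_{j-1}$. The operators $z_\nu-x_\nu t$ commute with $t$ and $\Psi$, and
$$\widetilde Z_\nu=(z_\nu-x_\nu t)+x_\nu(t+\Psi).$$
Hence the $\widetilde Z_\nu$ commute, and two applications of Lemma \ref{taylor} give
\begin{equation}\label{untruncated}
f_q(x;\widetilde Z)=f_q(x;z)+f\cdot(t+\Psi)^q.
\end{equation}

The last power is computed as in Jacobson's formula for $p$-th powers \cite[Chapter V]{Jac62}. A block crossing $j$ ordinary steps and not the special one equals $\binom qjt^{q-j}=0$. Consider a block crossing $j$ ordinary steps and the special one, and put $m=q-1-j=rL+h-j$. In $K$ we have
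$$\binom{q-1-a}{m-a}=\binom{-1-a}{m-a}=(-1)^{m-a}\binom ma\qquad(0\leq a\leq m).$$
If $b_0=h+1$, the block is therefore
$$\sum_a\binom{q-1-a}{m-a}t^aDt^{m-a}=(\operatorname{ad}t)^m(D)=(-1)^mD_{rL-m}.$$
If $b_0=1$ it is $D_{rL-m}$, by the same calculation with the factors reversed. Since $rL$ is even, in both cases the block is the identity for $j=h$ and zero for $j<h$. So $(t+\Psi)^q$ maps the copy $0$ identically to the copy $h+1$ and has no other block.

Now let $(a,b)\leq(a',b')$. The change of band along a word in $z',z'',x\Psi$ from the copy $b$ to the copy $b'$ determines the number of its letters $z''$. Hence, for any noncommutative polynomial, the block of its value at $Z$ from $(a,b)$ to $(a',b')$ is the component of its value at $\widetilde Z$ from the band $i+\delta(a,b)$ of the copy $b$ to the band $i+\delta(a',b')$ of the copy $b'$. In particular the $Z_\nu$ commute.

The second term of \eqref{untruncated} preserves bands, so it contributes only from $o$ to $\omega$. The first term could contribute only when $b=b'$. The degree in $W$ then rises by less than $(r+1)L$, so at least $q-(r+1)L\geq2L$ of the $q$ factors act on $E$. This contribution is zero.
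\end{proof}

\section{Construction of the base ring and of flat modules}

We now replace the coefficients from $P$ along the edges of the grid by matrices of variables of a thin map. For thinness, every label must account for a large tensor factor of $\Sigma$. At present nearly all of the degree is carried by the special label, and we redistribute it using the anticommutation relations of an exterior algebra. The split into two cases by majority is analogous to the use of covering codes in private information retrieval \cite{CGKS98}.

\subsection{Factoring the identity}
Let $\Lambda=\bigwedge K^n$. Let $e_\alpha$ be exterior multiplication by the $\alpha$-th basis vector and let $e_\alpha^*$ be its transpose, so that $e_\alpha e_\beta^*+e_\beta^*e_\alpha$ is $1$ if $\alpha=\beta$ and $0$ otherwise. Put $\Theta=P_1^{\otimes(2q-1)}$. Let $\pi\colon\Theta\to P_{2q-1}$ be multiplication, and fix a linear section $\iota$ of $\pi$.

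Put $m=80(r+h)\leq2q-1$. For $J\subseteq\{1,\dots,m\}$ define
$$\mathcal E_J\colon\Theta\to\End(\Lambda^{\otimes m})\otimes\Theta$$
as a tensor product of $2q-1$ maps. The $j$-th one sends $x_\alpha$ to $\sum_\beta e_\alpha e_\beta^*\otimes x_\beta$ if $j\in J$, to $\sum_\beta e_\beta^*e_\alpha\otimes x_\beta$ if $j\leq m$ and $j\notin J$, and to $x_\alpha$ if $j>m$. Then
\begin{equation}\label{sumJ}
\sum_J\mathcal E_J(\theta)=1\otimes\theta\qquad(\theta\in\Theta).
\end{equation}

Fix $J$. There are two cases.
\begin{enumerate}
\item[(I)] If $|J|\geq m/2$, take $b_0=h+1$, and assign to the ordinary labels $\lambda$ pairwise disjoint $40$-element subsets of $J$.
\item[(II)] If $|J|<m/2$, take $b_0=1$, and do the same with $\{1,\dots,m\}\setminus J$.
\end{enumerate}
Assign all remaining tensor factors to $*$. We obtain decompositions
$$\Theta=\Theta_*\otimes\bigotimes_\lambda\Theta_\lambda,\qquad\Lambda^{\otimes m}=\Lambda_*\otimes\bigotimes_\lambda\Lambda_\lambda,\qquad\mathcal E_J=\mathcal E_*\otimes\bigotimes_\lambda\mathcal E_\lambda.$$
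For ordinary $\lambda$, the space $\Theta_\lambda$ has a basis $\theta_\alpha$ indexed by the $\Gamma^2$ tuples $\alpha\in\{1,\dots,n\}^{40}$. We write $e_\alpha,e_\alpha^*$ for the corresponding tensor products of operators on $\Lambda_\lambda$. Then $\mathcal E_\lambda(\theta_\alpha)$ is $\sum_\beta e_\alpha e_\beta^*\otimes\theta_\beta$ in case (I), and $\sum_\beta e^*_\beta e_\alpha\otimes\theta_\beta$ in case (II).

For an ordinary vertical label $\sigma$, put
$$\eta_\sigma=\sum_\beta e_\beta^*\otimes\theta_\beta,\qquad\xi_\sigma(\theta_\alpha)=e_\alpha.$$
If we apply $\eta_\sigma$ and $\xi_\sigma(\theta)$ in the order in which $\sigma$ and $*$ occur in the grid, the composite is $\mathcal E_\sigma(\theta)$.

A horizontal label $\rho$ may occur before or after $*$, so it requires two factorizations. Let $I_\rho$ be a space of dimension $\Gamma$.

\begin{lemma}\label{square}
There are spaces $C_\rho^{00}=C_\rho^{11}=\Lambda_\rho\otimes K^\Gamma$, $C_\rho^{10}$ and $C_\rho^{01}$, and for $\epsilon=0,1$ there are matrices
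$$\eta^\epsilon_\rho\in\Hom(C_\rho^{0\epsilon},C_\rho^{1\epsilon})\otimes\Theta_\rho\otimes I_\rho,\qquad\xi_\rho^\epsilon(\theta)\in\Hom(C_\rho^{\epsilon0},C_\rho^{\epsilon1})\otimes I_\rho^*,$$
the latter linear in $\theta\in\Theta_\rho$, such that after pairing $I_\rho$ with $I_\rho^*$,
$$\xi_\rho^1(\theta)\eta^0_\rho=\eta^1_\rho\xi^0_\rho(\theta)=\mathcal E_\rho(\theta)\otimes1_{K^\Gamma}.$$
In case (I) we have $\dim C_\rho^{10}=\Gamma^{-1}\dim C_\rho^{00}$ and $\dim C_\rho^{01}=\Gamma\dim C_\rho^{00}$. In case (II) these two dimensions are exchanged.
\end{lemma}
\begin{proof}
Let $(\kappa_j)$ and $(i_j)$ be bases of $K^\Gamma$ and $I_\rho$. Identify the tuples $\alpha$ with pairs $(\alpha',\alpha'')\in\{1,\dots,\Gamma\}^2$. In case (I) take $C_\rho^{10}=\Lambda_\rho$ and $C_\rho^{01}=\Lambda_\rho\otimes K^\Gamma\otimes K^\Gamma$. For $y\in\Lambda_\rho$ set
\begin{align*}
\eta^0_\rho(y\otimes\kappa_j)&=\textstyle\sum_\beta(e_\beta^*y)\cdot(\theta_\beta\otimes i_j),\\
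\xi^1_\rho(\theta_\alpha)(y)&=\textstyle\sum_j(e_\alpha y\otimes\kappa_j)\cdot i_j^*,\\
\xi^0_\rho(\theta_\alpha)(y\otimes\kappa_j)&=(y\otimes\kappa_j\otimes\kappa_{\alpha'})\cdot i_{\alpha''}^*,\\
\eta^1_\rho(y\otimes\kappa_j\otimes\kappa_{\alpha'})&=\textstyle\sum_{\alpha'',\beta}(e_{(\alpha',\alpha'')}e_\beta^*y\otimes\kappa_j)\cdot(\theta_\beta\otimes i_{\alpha''}).
\end{align*}
Both composites are as claimed. For case (II), exchange $e$ and $e^*$ in these formulas and transpose all four matrices. This reverses the square, and the transpose of $e_\alpha^*e_\beta$ is $e_\beta^*e_\alpha$.
\end{proof}

\subsection{The grid maps}
We adjoin one more label $0$, so that there are $k$ in all. Below, $\sigma$ runs through the ordinary vertical labels and $\rho$ through the horizontal ones. Put
\begin{gather*}
V_0=P_{q-1}\otimes K^w,\qquad V_\sigma=P_1\otimes\Theta_\sigma,\qquad V_\rho=\Theta_\rho\otimes I_\rho,\\
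V_*=(P_{q-1+h})^*\otimes\Theta_*\otimes\bigotimes_\rho I_\rho^*.
\end{gather*}
The \emph{grid map} $\mu_J$ from the tensor product of these spaces to $\Sigma$ is defined as follows. Multiply the factor $P_{q-1}$ by the $h$ displayed factors $P_1$, and pair the result with $(P_{q-1+h})^*$. Pair each $I_\rho$ with $I_\rho^*$. What remains lies in $\Theta\otimes K^w$, and we apply $\pi$ to it.

\begin{lemma}\label{thin}
The map $\mu_J$ is thin.
\end{lemma}
\begin{proof}
We show that $\dim\overline V_U\leq wn^{2q-1}/\Gamma^{k-|U|}$. If $*\notin U$, then by \eqref{numerics},
$$\dim V_U\leq wn^{q-1+h}\Gamma^{2h+3r}\leq wn^{2q-1}/\Gamma^k.$$
If $*\in U$, first carry out all pairings within $V_U$, letting $P$ act on its graded dual by contraction. The dimension of the resulting space bounds that of $\overline V_U$, and we compare it with $\dim(\Theta\otimes K^w)=wn^{2q-1}$. A missing label $\rho$ removes a factor $\Gamma^2$ and leaves $I_\rho^*$, of dimension $\Gamma$. A missing label $\sigma$ removes a factor $\Gamma^2$ and leaves one degree in the dual of $P$, which contributes at most $n\leq\Gamma$. If $0$ is missing, a factor $w$ is replaced by at most $n^{q-1}=w/\Gamma$. So each missing label gains a factor $\Gamma$.
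\end{proof}

To a vertex $\bv=(a,b)$ we attach the space
$$C_\bv=\Lambda_*\otimes\bigotimes_\sigma\Lambda_\sigma\otimes\bigotimes_{j=1}^rC_{\rho_j}^{\epsilon_j\epsilon},$$
where $\epsilon_j=1$ exactly when $j\leq a$, and $\epsilon=1$ exactly when $b\geq b_0$. Then $C_o=C_\omega=\Lambda^{\otimes m}\otimes(K^\Gamma)^{\otimes r}$, and Lemma \ref{square} gives
\begin{equation}\label{dims}
\dim C_\bv=\Gamma^{-\delta(\bv)}\dim C_o\ \text{ in case (I)},\qquad\dim C_\bv=\Gamma^{\delta(\bv)}\dim C_o\ \text{ in case (II)}.
\end{equation}

Let $\bv\to\bv'$ be an edge with label $\lambda$. The entries $u$ of the $Z_\nu$ along this edge lie in $K$, $P_1$ or $P_{rL+1}$, according as $\lambda$ is $\rho$, $\sigma$ or $*$. In these three cases we define $[u]\in\Hom(C_\bv,C_{\bv'})\otimes V_\lambda$ by
$$[u]=u\,\eta_\rho^\epsilon,\qquad[u]=u\otimes\eta_\sigma,\qquad[u]=\sum_\tau\tau^*\otimes\xi(\iota(\tau u)).$$
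The first two act as the identity on the other tensor factors. In the third, $\tau$ runs through the monomial basis of $P_{q-1+h}$, and $\xi=\mathcal E_*\otimes\bigotimes_\sigma\xi_\sigma\otimes\bigotimes_j\xi^{\epsilon_j}_{\rho_j}$, a linear map on $\Theta$.

\begin{lemma}\label{paths}
Work over the ring of a family containing $\mu_J$. Consider a directed path from $\bv$ to $\bv'$, with entries $u_1,\dots,u_j$ on its edges, and put $u=u_1\cdots u_j\in P$.
\begin{enumerate}
\item The matrix $[u_j]\cdots[u_1]$ is a linear function of $u$, and this function depends only on $\bv$ and $\bv'$.
\item For $u_0\in V_0$, the same is true of $u_0[u_j]\cdots[u_1]$ as a function of $u_0u\in P\otimes K^w$.
\item If $\bv=o$, $\bv'=\omega$ and $u_0u=f\otimes y$, then the matrix in (2) is $(1\otimes\pi)\mathcal E_J(\iota f)\otimes y$, tensored with the identity of $(K^\Gamma)^{\otimes r}$.
\end{enumerate}
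\end{lemma}
\begin{proof}
The set $U$ of labels involved depends only on $\bv$ and $\bv'$. By the definition of $\overline V_U$, we may test the assertions after completing with a pure tensor in the remaining labels and applying $\mu_J$.

If $*\notin U$, the matrices $\eta$ along the path act on distinct tensor factors and do not depend on the path, while $\mu_J$ sees the $u_i$ only through their product.

If $*\in U$, the sum over $\tau$ collapses, and the argument of $\iota$ becomes the product of all the factors from $P$, including those of the completing tensor. Two paths from $\bv$ to $\bv'$ then differ only in the order of operators on distinct tensor factors, and in the order of $\eta_\rho$ and $\xi_\rho$ for $\rho\in U$. The latter is immaterial by Lemma \ref{square}. This proves (1) and (2).

On a path from $o$ to $\omega$, every pair $\eta_\lambda,\xi_\lambda$ composes to $\mathcal E_\lambda$, which gives (3).
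\end{proof}

\subsection{The ring $R$ and the modules $M(E)$}
Let $\mathcal U=K^{p|\mathcal G|}$. Its identity has trace zero, so by Lemma \ref{traceless} we may fix an expression
\begin{equation}\label{nilpotent}
1_{\mathcal U}=\sum\bu\otimes\varphi
\end{equation}
as a sum of $O(1)$ maps of rank one with $\varphi(\bu)=0$.

Let $\gamma$ run through the tuples $(i,i',J,\bu\otimes\varphi)$, where $0\leq i,i'\leq nq$, $J\subseteq\{1,\dots,m\}$, and $\bu\otimes\varphi$ is a term of \eqref{nilpotent}. \emph{We define $R$ to be the ring of the family consisting of one copy of $\mu_J$ for each $\gamma$, together with $n$ copies of the chain map.} This is a family of $O(n^2)$ thin maps. So $R$ is standard graded, $R_k=\Sigma$, and
\begin{equation}\label{growth}
\dim R_{k-j}=O(n^2N/\Gamma^j)\qquad(1\leq j\leq k).
\end{equation}

We map $V_0$ to $R_1$ by sending an element to the sum of its copies over all $\gamma$. Its image annihilates itself and all variables of the chain maps. Let $G_j\in V_0\otimes T_q$ be the image of $s_j$ under the linear map $f\otimes y\mapsto f_q(x;z)\otimes y$. We regard $G_j$ as an element of $R\otimes T$.

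\begin{theorem}\label{modules}
There is a $T$-module $M_0$ of dimension $n^{O(n)}$, killed by $(z)^{2L}$ and having $K$ as a direct summand, with the following property. Let $E$ be a finite dimensional $T$-module killed by $(z)^L$. Then one can add to the action of each $z_\nu$ on
$$M(E)=R\otimes M_0\otimes E$$
a matrix of linear forms in the variables of the grid maps, so that the resulting operators commute with each other and with $\End_T(E)$, and $G_j$ acts as multiplication by $s_j$ for every $j$.
\end{theorem}
\begin{proof}
Put $B_{i,i'}=\Lambda^{\otimes m}\otimes(K^\Gamma)^{\otimes(r+nq-i+i')}$ and
$$M_0=\bigoplus_{0\leq i,i'\leq nq}W_i\otimes W_{i'}\otimes\mathcal U\otimes B_{i,i'},$$
where $T$ acts on the first two factors. The assertions about $M_0$ are clear.

Fix $\gamma=(i,i',J,\bu\otimes\varphi)$, and suppose $J$ is in case (I). Choose a basis of $\mathcal U$ containing distinct vectors $\bu_\bv$, for $\bv\in\mathcal G$, such that $\bu_\omega=\bu$ and $\varphi$ is the coordinate function of $\bu_o$. Whenever $W_{i+\delta(\bv)}\neq0$, we can use \eqref{dims} to identify
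$$C_\bv\otimes(K^\Gamma)^{\otimes(nq-i+i')}\cong B_{i+\delta(\bv),i'}.$$
At $o$ and $\omega$ we use the tautological identification. In this way we attach to the vertices the independent direct summands
$$W_{i+\delta(\bv)}\otimes(W_{i'}\otimes E)\otimes\bu_\bv\otimes B_{i+\delta(\bv),i'}$$
of the $T$-module $M_0\otimes E$.

Take the operators $Z_\nu$ of Lemma \ref{identity} for the module $W_{i'}\otimes E$. In their blocks along the edges, replace each entry $u$ by $[u]$, using the variables of the $\gamma$-th copy of $\mu_J$. Extending by zero, we get an operator $Z_\nu^\gamma$ on $M(E)$. In case (II) we do the same with the roles of the two bands exchanged, using $B_{i,i'+\delta(\bv)}$. Again the dimensions match by \eqref{dims}.

Let $z_\nu$ now act by its original action plus $\sum_\gamma Z_\nu^\gamma$, and expand a commutator or $G_j$. The terms containing no $Z^\gamma_\nu$ add up to zero, since $M_0\otimes E$ is a $T$-module killed by $(z)^{3L}$. Terms involving two different $\gamma$ vanish. The terms involving a single $\gamma$ are sums over directed paths in the grid, so by Lemma \ref{paths} each of their blocks is a linear image of the corresponding block in Lemma \ref{identity}.

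Hence the commutators vanish, and $\gamma$ contributes to $G_j$ only from $o$ to $\omega$, by the matrix in Lemma \ref{paths}(3). By \eqref{sumJ}, summing over $J$ gives $s_j\cdot(\bu\otimes\varphi)$ on the summand indexed by $(i,i')$. By \eqref{nilpotent}, the total is multiplication by $s_j$. Finally, all the added blocks act as the identity on the factor $E$, so they commute with $\End_T(E)$.
\end{proof}

\section{From flat modules to flat algebras}

We need a module like $M(E)$ that is also cyclic. We first construct modules generated by one element together with a submodule that is killed in bounded degree. We then glue two such modules so that this submodule is absorbed.

\subsection{Many forms with few syzygies}

\begin{lemma}\label{forms}
In a polynomial ring $K[v]$ with $n^{15}$ variables there are forms $g_1,\dots,g_N$ of degree $q$ whose syzygies of degree at most $n^5$ are all generated by the Koszul syzygies.
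\end{lemma}
\begin{proof}
Choose $q$-element subsets $I_1,\dots,I_N$ of $\{1,\dots,n^{10}\}$ uniformly and independently. The probability that two of them coincide is $O(N^2n^{-10q})$. The probability that some set of size $n^5$ contains $n^5$ of them is at most $(n^{10}Nn^{-5q})^{n^5}$. As $N\leq n^{4q}$, we may assume that neither happens.

Take variables $v_{a,i}$ with $a\leq n^5$ and $i\leq n^{10}$, and put $g_j=\sum_a\prod_{i\in I_j}v_{a,i}$. These forms are homogeneous for the multigrading by $i$. A multihomogeneous syzygy of degree at most $n^5$ therefore involves fewer than $n^5$ of them. Assign distinct indices $a(j)$ to the $j$ involved. Give weight one to the variables $v_{a(j),i}$ with $i\in I_j$, and weight zero to the others. The terms of highest weight of these $g_j$ are pairwise coprime monomials. So these $g_j$ form a regular sequence, and the claim follows.
\end{proof}

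\subsection{Modules that are cyclic up to a shallow submodule}
Let $Y$ be a finite dimensional standard graded $K$-algebra, and put $A=K[z,v]\otimes Y$. We grade $A$ by real \emph{weights}: the variables $z,v$ have weight $1$, and the generators of $Y$ have a fixed weight in $(0,1]$. Put
$$\cB=(R\otimes A)[y_0]\big/\big(y_0^p,\ g_j+G_j-s_j\mid1\leq j\leq N\big),\qquad\Delta=(k+1)(kq+1).$$

\begin{theorem}\label{capping}
Let $kq\leq d\leq n^5-q$. There is a $\cB$-module $M$, finite and free over $R$, with an element $m_0$ and a submodule $Q$ such that:
\begin{enumerate}
\item $M=\cB m_0+Q$;
\item $A_{\geq\Delta}Q=0$ and $A_{\geq(k+1)(d+1)}M=0$;
\item some $\cB$-linear map $M\to\cB/A_{>d-kq}\cB$ sends $m_0$ to $1$ and $Q$ to $0$;
\item $\dim M\leq n^{O(n)}\cdot\dim A_{\leq2q}\cdot\dim A_{\leq d+q}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\g=(g_1,\dots,g_N)A$ and $\overline A=A/\g$. Let $\mathcal P$ consist of the noncommutative polynomials in the generators of $A$ that vanish in $A$, together with $g_1,\dots,g_N$. For $\psi\in\mathcal P$ put $\chi_j(\psi)=1$ if $\psi=g_j$, and $\chi_j(\psi)=0$ otherwise. We must find operators at which every $\psi\in\mathcal P$ takes the value $\sum_j\chi_j(\psi)(s_j-G_j)$, and an operator $y_0$ commuting with them such that $y_0^p=0$.

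\smallskip
\noindent\emph{Step 1: the truncation and its extensions.}
Put $F=\overline A/\overline A_{>d}$ and $H=\overline A_{>d}/\overline A_{>d+q}$. By Lemma \ref{forms}, the module $\widehat F=A/(\g^2+A_{>d+q})$ has a filtration with factors $F$, $H$ and $\g\widehat F\cong\Sigma\otimes F$, where $g_j$ corresponds to $s_j\otimes1$. Split this filtration as graded vector spaces. A generator $\zeta$ of $A$ acts by a matrix
$$\begin{pmatrix}\zeta_F&0&0\\ \zeta^+&\zeta_H&0\\ \sum_js_j\otimes\zeta_j&\sum_js_j\otimes\zeta_j^-&1\otimes\zeta_F\end{pmatrix}.$$
Each $\psi\in\mathcal P$ vanishes on $\widehat F$ except in the corner block, which is $\sum_j\chi_j(\psi)s_j\otimes1_F$. The maps $\zeta_j$ lower weights by less than $q$, and $\zeta_j^-(H)\subseteq F_{>d-q}$.

By a \emph{bridge} we mean a system of block lower triangular operators on a space $H\oplus B\oplus H$, one for each generator $\zeta$, with the following properties. The space $B$ is a graded $\overline A$-module whose weights lie in a half-open interval of length $2q$. The diagonal blocks are the actions of $\zeta$. Each $\psi\in\mathcal P$ vanishes except in the corner block, which we denote by $\beta(\psi)\in\End(H)$.

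We need two bridges for each $j$. The first has $B=F_{>d-q}$, subdiagonal blocks $\zeta_j^-$ and $\zeta^+$, and zero corner blocks. Call its corner function $\beta_j$.

For the second, let $\mathcal Z$ be the kernel of the multiplication $\mathcal F=A\otimes H\to H$. The module $\mathcal F/(\g\mathcal Z+\mathcal F_{>d+2q})$ has a filtration with factors
$$H,\qquad B=(\mathcal Z/\g\mathcal F)_{\leq d+2q},\qquad\g\otimes_AH\cong\Sigma\otimes H.$$
Projecting the last factor to its $j$-th coordinate gives a bridge with corner function $\chi_j\cdot1_H$.

\smallskip
\noindent\emph{Step 2: a first approximation.}
For the chain map of Section \ref{rings}, put $\Pi_i=(X_1\otimes\dots\otimes X_i)^*$, with $\Pi_0=K$. Tensoring with the canonical element of $X_i^*\otimes X_i$ gives a matrix $t_i\colon\Pi_{i-1}\to\Pi_i$ with entries in $X_i$. Write $t_{i',i}=t_{i'}\cdots t_{i+1}$. A preimage of $s\in\Sigma$ under the chain map is a linear form $\ev_s$ on $\Pi_k$, and $\ev_st_{k,0}=s$ in $R$.

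Use the first copy of the chain map. For $1\leq l\leq p$, let $\zeta$ act on $R\otimes(F\oplus(H\otimes\Pi_l))$ by
$$\begin{pmatrix}\zeta_F+\sum_j(s_j-G_j)\zeta_j&\ \sum_j\zeta_j^-\otimes\ev_{s_j}t_{k,l}\\ \zeta^+\otimes t_{l,0}&\zeta_H\otimes1\end{pmatrix},$$
where $G_j$ acts through the $T$-module structure of $F$. Let $M_1$ be the direct sum over $l$. Let $y_0$ map the $l$-th summand to the next by $1_F\oplus(1_H\otimes t_{l+1})$, and kill the last one. Then $y_0^p=0$, and $y_0$ commutes with every $\zeta$.

We evaluate $\psi\in\mathcal P$ on the $l$-th summand by comparison with $\widehat F$. A word that leaves one of the two blocks and returns to it has entries in the socle of $R$, so it can contain no further nonconstant letter. Also, a word containing a letter $G_j\zeta_j$ can contain no other nonconstant letter. The off-diagonal blocks of $\psi$ therefore vanish.

In the block of $F$, the words containing a letter $s_j\zeta_j$ and the words passing through $H$ add up to $\sum_j\chi_j(\psi)s_j$. The words containing a letter $-G_j\zeta_j$ add up to $-\sum_j\chi_j(\psi)G_j$. Indeed, the words through $H$ that are absent from this second sum take values in $F_{>d-q}$, which $G_j$ kills.

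The block of $H\otimes\Pi_l$ is
$$\sum_j\beta_j(\psi)\otimes O_{j,l},\qquad\text{where } O_{j,l}=t_{l,0}\ev_{s_j}t_{k,l}\in\End(\Pi_l)\otimes\Sigma.$$
The value of $G_j$ at the new operators is unchanged on $F$, and it is zero on $H\otimes\Pi_l$ because $(z)^qH=0$.

Put $\Pi=\bigoplus_{l=1}^p\Pi_l$ and $O_j=\bigoplus_lO_{j,l}$. It remains to change the value of every $\psi$ on $H\otimes\Pi$ by
\begin{equation}\label{defect}
\sum_j\chi_j(\psi)1_H\otimes s_j1_\Pi-\sum_j\beta_j(\psi)\otimes O_j.
\end{equation}

\smallskip
\noindent\emph{Step 3: the correction.}
Each $O_{j,l}$ has trace $s_j$, so $O_j$ has trace $ps_j=0$. The identity of $\Pi$ is traceless too, as $p$ divides $\Gamma$. By Lemma \ref{traceless}, we can write \eqref{defect} as a sum of $n^{O(1)}$ terms
$$\beta(\psi)\otimes s\cdot(\bu\otimes\varphi),\qquad s\in\Sigma,\quad\bu\in\Pi,\quad\varphi\in\Pi^*,$$
where $\beta$ comes from one of our bridges. Moreover we can sort these terms into $O(\log n)$ groups so that $\varphi(\bu')=0$ for any two terms of a group, equal or not. Give each group its own unused copy of the chain map.

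Consider one term. As $(k-1)L\geq2q$, we can cut its module $B$ by increasing weight into subquotients $B_1,\dots,B_{k-1}$, each killed by $A_{\geq L}$. Put $B_0=B_k=H$, and let $\zeta_{i',i}\colon B_i\to B_{i'}$ be the blocks of the bridge. Let $E$ be the direct sum, over all terms, of the $\overline A$-modules $B_i\otimes\Pi_i$ with $0<i<k$.

By Theorem \ref{modules}, $M(E)$ is a $\cB$-module on which $v$ and $Y$ act through $E$ and $y_0$ acts as zero. Since $K$ is a direct summand of $M_0$, we may regard $E$ as a direct summand of the $A$-module $M_0\otimes E$. Put $M=M_1\oplus M(E)$. For each term and all $i<i'$, add to the action of $\zeta$ the block $\zeta_{i',i}\otimes t_{i',i}$. If $i=0$ we precede this block by $1\otimes\varphi\colon H\otimes\Pi\to H$. If $i'=k$ we follow it by $1\otimes\bu\ev_s\colon H\otimes\Pi_k\to H\otimes\Pi$.

In a nonzero word containing a new block, all nonconstant letters belong to the same group. Such a word cannot enter $H\otimes\Pi$ and leave it again, because $\varphi(\bu')=0$. So it stays in a single bridge. Each term therefore changes the value of $\psi$ by exactly $\beta(\psi)\otimes s\cdot(\bu\otimes\varphi)$. The new blocks do not affect $G_j$, and their products with $y_0$ vanish in both orders. Hence $M$ is a $\cB$-module.

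\smallskip
\noindent\emph{Step 4: properties (1)--(4).}
Let $m_0$ be the element $1$ of the first copy of $F$, and put
$$Q=\Big(\sum_{i=1}^k\m^i\otimes F_{>d-iq}\Big)^{\oplus p}\oplus(R\otimes H\otimes\Pi)\oplus M(E).$$
This is a submodule by the weight estimates of Step 1. Since $M/(Q+\m M)=F[y_0]/(y_0^p)$, Nakayama's lemma gives (1).

The $k+1$ factors of the filtration $Q\cap\m^iM$ are killed by $A_{>kq}$; note here that $A_{\geq4L}$ kills $M_0\otimes E$. The factors of the filtration $\m^iM$ are killed by $A_{>d}$. As the generators of $A$ have weight at most one, (2) follows.

In $\cB$ we have $\g^2=0$ and $V_0\g=0$. So the natural map $A\to\cB/A_{>d-kq}\cB$ factors through $\widehat F$. It kills $H$, and it sends $s_j\otimes a$ to $(s_j-G_j)a$. Restrict it to the subspace $F$, multiply by $y_0^{l-1}$ on the $l$-th copy of $F$, and extend $R$-linearly and by zero on the other summands of $M$. Comparing the matrices of Steps 1 and 2 shows that this map is $\cB$-linear, and it kills $Q$. This proves (3).

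Finally, each of our bridges has $\dim B\leq\dim A_{\leq2q}\cdot\dim A_{\leq d+q}$, while $R$ and the $\Pi_i$ have dimension $n^{O(1)}$. This gives (4).
\end{proof}

\subsection{An algebra with a large isotypic ideal}

\begin{lemma}\label{segre}
There are a finite dimensional standard graded $K$-algebra $Y'$ with $2n^{11}$ generators, an integer $i_0\leq12n^7$, and a $Y'$-module $\cK$ such that, with $Y=Y'/Y'_{\geq i_0}$:
\begin{enumerate}
\item $Y'_{\geq i_0}$ is a direct sum of $2^{n^2}$ copies of $\cK$;
\item $\cK$ has a submodule $\cK'$ that is free over $Y'/Y'_{\geq n^3}$ of rank at least $n^{n^5}\dim Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $a=n^2$, $b=n^3$ and $\kappa=4ab$. In variables $y_1,y_1',\dots,y_a,y_a'$, consider the $2^a$ monomials $\mu$ in which each pair $(y_i,y_i')$ has exponents $(2\kappa,\kappa)$ or $(\kappa,2\kappa)$. Let $Y^0$ be the monomial algebra whose basis consists of their divisors, and put $i_0=3a\kappa-\kappa+1$. A divisor of degree at least $i_0$ has the form $\mu/\nu$ with $\deg\nu<\kappa$, for a unique $\mu$, and all such $\nu$ occur. Hence $Y^0_{\geq i_0}$ is a direct sum of $2^a$ isomorphic graded modules, one for each $\mu$.

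Put $i_1=3a\kappa-2ab$. Take $n^9$ further variables $u$, and form the truncated Segre product
$$Y'=\bigoplus_{i<i_1+b}Y^0_i\otimes K[u]_i.$$
Then (1) holds, with $\cK$ the summand belonging to one $\mu$.

Choose a maximal set $\Omega$ of monomials in $K[u]_{i_1}$ whose pairwise least common multiples have degree at least $i_1+b$. Put $\nu_0=\prod_i(y_iy_i')^b$. The elements $(\mu/\nu_0)\otimes u^\alpha$ with $u^\alpha\in\Omega$ generate a submodule $\cK'$ of $\cK$, and they are a basis of it over $Y'/Y'_{\geq b}$.

For $i<i_1$ we have $\dim K[u]_{i+1}\geq n\dim K[u]_i$, and $i_1-(i_0-1)=2n^5$. By maximality of $\Omega$,
$$|\Omega|\geq\frac{\dim K[u]_{i_1}}{(n^9+1)^{2b}}\geq n^{2n^5-O(n^3)}\dim K[u]_{i_0-1}.$$
Since $\dim Y\leq(2\kappa+1)^{2a}\dim K[u]_{i_0-1}$, this proves (2).
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{technical}]
Write $\cB_0$ for the ring $\cB$ formed with $K$ in place of $Y$. Apply Theorem \ref{capping} to $\cB_0$ with $d=\Delta+kq$. We get a $\cB_0$-module $M'$, free over $R$, which surjects onto $\cB_0/(z,v)^\Delta$ and is killed by $(z,v)^{\Delta'}$ for some $\Delta'=O(1)$. Its dimension is $n^{O(n)}\leq2^{n^2}$. So if $C=\cB_0/(z,v)^{\Delta'}$, there is a surjection $C^{\oplus2^{n^2}}\to M'$.

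Take $Y'$, $Y$, $\cK$ and $\cK'$ from Lemma \ref{segre}. Pushing out $Y'\otimes C$ along the surjection
$$Y'_{\geq i_0}\otimes C\cong\cK\otimes C^{\oplus2^{n^2}}\to\cK\otimes M'$$
gives an exact sequence of $\cB_0\otimes Y'$-modules
\begin{equation}\label{pushout}
0\to\cK\otimes M'\to\mathcal N\to Y\otimes C\to0,
\end{equation}
in which $\cK\otimes M'=Y'_{\geq i_0}\mathcal N$. The grading of $Y'$ splits this sequence over $\cB_0$.

Next apply Theorem \ref{capping} to $\cB=\cB_0\otimes Y$. Give the generators of $Y$ weight $\Delta/n^3$, and take
$$d=i_0\Delta/n^3+\Delta'+kq=O(n^4).$$
We get a module $M$ with a submodule $Q$. By (3) there is a surjection $M\to Y\otimes C$ that kills $Q$. Pulling back \eqref{pushout} along it gives
$$0\to\cK\otimes M'\to\widetilde M\to M\to0.$$
Over $\cB_0$ we have $\widetilde M=M\oplus(\cK\otimes M')$. Because $Q$ maps to zero in $Y\otimes C$, the subspace $Q\oplus(\cK\otimes M')$ is a direct sum of $\cB_0\otimes Y'$-submodules.

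By (2), $Q$ is killed by $(z,v)^\Delta$ and by $Y'_{\geq n^3}$. By (4),
$$\dim Q\leq n^{O(n^4)}\dim Y\leq n^{n^5}\dim Y.$$
On the other hand, $\cK'\otimes M'$ surjects onto a free module of at least this rank over $(Y'/Y'_{\geq n^3})\otimes\cB_0/(z,v)^\Delta$. Hence there is a $\cB_0\otimes Y'$-linear surjection $\phi\colon\cK'\otimes M'\to Q$. Define
$$S=\widetilde M\big/\{(\phi(y),y)\mid y\in\cK'\otimes M'\}.$$
As an $R$-module, $S\cong M\oplus((\cK/\cK')\otimes M')$. So $S$ is nonzero, finite and free over $R$.

Let $\mathfrak N$ be the maximal ideal of $\cB_0\otimes Y'$ generated by $\m$, $z$, $v$, $y_0$ and $Y'_1$. It acts nilpotently on $\widetilde M$. Since $Y'_{\geq i_0}$ kills $M$, we have $\cK\otimes M'=Y'_{\geq i_0}\widetilde M\subseteq\mathfrak N\widetilde M$. As $\phi$ is surjective, the image of $Q$ in $S$ lies in $\mathfrak NS$ as well. So $S/\mathfrak NS$ is a quotient of $M/(Q+\mathfrak NM)$, which is spanned by $m_0$. Thus $S$ is a cyclic module, that is, a quotient ring of $\cB_0\otimes Y'$.

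The ring $(S,\n)$ is Artinian local with residue field $K$. It is generated over $R$ by
$$c=n+n^{15}+1+2n^{11}$$
elements of $\n$. In $S$ we have $s_j=g_j+G_j\in\n^q\subseteq\n^{k+1}$ for all $j$, so Lemma \ref{criterion} applies. By \eqref{growth},
$$\varepsilon_0=O\Big(n^2\sum_{j=1}^k(c/\Gamma)^j\Big)=O(n^{-3}).$$
Since $k$ does not depend on $n$, the theorem follows by taking $n$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $R\to S$ from Theorem \ref{technical} with $\varepsilon=1$, so that $H_S(t)<H_R(t)$ for some $0<t<1$. Adjoining $d$ power series variables to both rings gives a finite free extension of complete Cohen--Macaulay local rings of Krull dimension $d$, and multiplies both Hilbert series by $(1-t)^{-d}$. The strict inequality at $t$ therefore persists, and it persists under every sum transform. It is incompatible with a coefficientwise inequality in the other direction.
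\end{proof}

\begin{remark}
Positive characteristic enters through Lemma \ref{taylor}, through the action of the $D_i$ on the finite dimensional algebra $W$ in Lemma \ref{identity}, and through the vanishing of the traces in \eqref{nilpotent} and \eqref{defect}. The degree $k$ grows with $p$, so the examples do not pass to characteristic zero by a limiting argument.
\end{remark}

\begin{thebibliography}{CGKS98}

\bibitem[Ben70]{Ben70} B.~M. Bennett, \emph{On the characteristic functions of a local ring}, Ann. of Math. (2) \textbf{91} (1970), 25--87.

\bibitem[CGKS98]{CGKS98} B.~Chor, O.~Goldreich, E.~Kushilevitz, and M.~Sudan, \emph{Private information retrieval}, J. ACM \textbf{45} (1998), 965--981.

\bibitem[Her90]{Her90} B.~Herzog, \emph{Lech--Hironaka inequalities for flat couples of local rings}, Manuscripta Math. \textbf{68} (1990), 351--371.

\bibitem[Her94]{Her94} B.~Herzog, \emph{Kodaira--Spencer maps in local algebra}, Lecture Notes in Mathematics, vol. 1597, Springer, 1994.

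\bibitem[Hir70]{Hir70} H.~Hironaka, \emph{Certain numerical characters of singularities}, J. Math. Kyoto Univ. \textbf{10} (1970), 151--187.

\bibitem[Jac62]{Jac62} N.~Jacobson, \emph{Lie algebras}, Interscience, 1962.

\bibitem[LL81]{LL81} T.~Larfeldt and C.~Lech, \emph{Analytic ramifications and flat couples of local rings}, Acta Math. \textbf{146} (1981), 201--208.

\bibitem[Lec60]{Lec60} C.~Lech, \emph{Note on multiplicities of ideals}, Ark. Mat. \textbf{4} (1960), 63--86.

\bibitem[Lec64]{Lec64} C.~Lech, \emph{Inequalities related to certain couples of local rings}, Acta Math. \textbf{112} (1964), 69--89.

\bibitem[Ma17]{Ma17} L.~Ma, \emph{Lech's conjecture in dimension three}, Adv. Math. \textbf{322} (2017), 940--970.

\bibitem[Ma23]{Ma23} L.~Ma, \emph{Lim Ulrich sequences and Lech's conjecture}, Invent. Math. \textbf{231} (2023), 407--429.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Lech's multiplicity conjecture}, preprint, September 2026, \url{https://github.com/openai/math}.

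\bibitem[Ric02]{Ric02} T.~Richter, \emph{Lech inequalities for deformations of singularities defined by power products of degree 2}, Beitr\"age Algebra Geom. \textbf{43} (2002), 33--37.

\end{thebibliography}
\end{document}
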